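\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,enumerate,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{E}}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{\Large\sf A Theorem of the Alternative for Logarithmic Sobolev Inequalities and Approximation of the Log-Sobolev Constant within $4\%$ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The log-Sobolev constant of a reversible Markov chain controls its hypercontractivity and gives strong bounds on its mixing time. It is the value of a nonconvex minimization problem, and how well it can be estimated is an old question. For a chain with $n$ states and uniform stationary distribution, the classical estimates determine it within a factor $O(\log\log n)$. In this paper, we give a randomized polynomial-time algorithm that determines it within a factor $1.04$ for every finite reversible chain. More precisely, any fixed factor above $\frac32\log 2=1.0397\ldots$ can be attained. The algorithm rests on a theorem of the alternative: either the logarithmic Sobolev inequality holds, or a slightly stronger inequality is refuted by the spectral gap or by the leaves of a small branching random walk. The proof uses the hidden convexity of forms with nonpositive off-diagonal coefficients and a H\"older inequality for mixtures of nonnegative functions.
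\end{abstract}

\section{Introduction}

Logarithmic Sobolev inequalities were shown by Gross [1] to be equivalent to hypercontractivity, and Diaconis and Saloff-Coste [2] made them a standard tool for finite Markov chains. The best constant $\alpha$ in such an inequality is much less accessible than the spectral gap $\lambda$, since it is not an eigenvalue. Saloff-Coste [3] asked whether one can compute or estimate it, and stressed the difficulty of doing so. Even the walk on an even cycle needed a separate study [4]. Faust and Fawzi [5] obtained certified lower bounds on $\alpha$ by semidefinite programming. These are very accurate on their examples, but come with no worst-case approximation ratio.

We consider the algorithmic form of the question: \emph{given the transition rates of a reversible chain, can $\alpha$ be approximated within a constant factor in polynomial time?} Let $\pi_*$ be the least stationary probability and let $\tau$ be the $L^2$ mixing time. It is shown in [2] that
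\begin{equation}\label{eq:classical}
\frac{\lambda}{2+\log(1/\pi_*)}\le \alpha\le\frac\lambda2
\qquad\mbox{and}\qquad
\frac1{2\alpha}\le\tau\le\frac{4+\log_+\log(1/\pi_*)}{4\alpha}.
\end{equation}
As $\tau$ is easy to compute, this gives the ratio $O(\log\log(1/\pi_*))$, which is the best general guarantee known to us. The constant $\alpha$ is also characterized, up to a universal factor, by the Dirichlet eigenvalues of subsets of the state space [6,7]. This characterization involves exponentially many sets. For sets of a prescribed small measure it leads to the small-set expansion problem, where the known approximation ratios deteriorate as the measure decreases [8] and hardness is conjectured [9].

Another route is to decide whether the $L^p\to L^q$ norm of the semigroup equals one for suitable $p<q$. For nonnegative matrices, the accurate algorithms of [10,11] cover only the opposite range $p\ge q$. For general matrices, the $2\to4$ norm has no polynomial-time constant-factor approximation under the Exponential Time Hypothesis [12], and the recent algorithm of [13] loses a power of the dimension. The algorithms for polynomials with nonnegative coefficients lose either a power of the dimension [14] or an additive term proportional to a matrix norm that can be very large [15]. None of these guarantees decides whether the norm is close to one.

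Our aim is to answer the question affirmatively. One step uses sign structure, as does the work of Hu, Li and Qi [16] on tensors with nonpositive off-diagonal entries. They replace a mixture of vectors by its coordinatewise power mean, control the replacement by H\"older's inequality, and deduce a theorem of the alternative that makes a nonconvex problem tractable. A Dirichlet form has this sign structure. The entropy term is not preserved by their replacement, so their theorem does not apply to $\alpha$. The order-two case of their inequality yields Picone's inequality, which helps turn a failure of the logarithmic Sobolev inequality into a positive solution of a quadratic fixed-point equation. A H\"older inequality resembling theirs then controls the mixtures produced by iterating that equation.

We obtain the following results.
\begin{itemize}
\item First, we prove a theorem of the alternative (Theorem \ref{th:alt}). Roughly, if $\alpha<1/(3t)$, then a bound on $\alpha$ close to $(\log 2)/(2t)$ has a certificate that is easy to find. The certificate is the spectral gap, or a word of bounded length over the state space, or a word of length $O(\log n)$ that a branching random walk produces with probability $n^{-O(1)}$.
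\item Second, we deduce a randomized polynomial-time algorithm whose output $\widehat\alpha$ always satisfies $\alpha\le\widehat\alpha$, and satisfies $\widehat\alpha\le1.04\,\alpha$ with probability at least $0.99$ (Theorem \ref{th:alg}). No assumption on $\pi_*$ is needed. Constant-factor algorithms for hypercontractivity times and for a weighted small-set expansion parameter follow.
\end{itemize}
The method does not reach ratios arbitrarily close to one, and its polynomial running time has a very large exponent.

Section 2 fixes notation and introduces the branching kernels. Section 3 proves the theorem of the alternative. Section 4 contains the algorithm, its consequences and two examples. We finish with some open questions.

\section{Preliminaries: Reversible Chains and Branching Kernels}

\subsection{Notation and Known Facts}

Let $\Omega$ be a set of $n\ge2$ states. Let $L$ be an irreducible generator on $\Omega$, so that $L(x,y)\ge0$ for $x\ne y$ and each row sums to zero. We assume that $L$ is reversible with stationary distribution $\pi$, that is, $\pi(x)L(x,y)=\pi(y)L(y,x)$. A transition matrix $K$ corresponds to $L=K-I$. Logarithms are natural unless a base is shown. For $f,h\colon\Omega\to\mathbb{R}$, put
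\[
\E f=\sum_x\pi(x)f(x),\qquad \langle f,h\rangle=\E[fh],\qquad \|f\|_p=(\E|f|^p)^{1/p}.
\]
The norm $\|f\|_p$ is nondecreasing in $p$. The Dirichlet form is
\[
\Dir(f,h)=-\langle f,Lh\rangle=\frac12\sum_{x\ne y}\pi(x)L(x,y)\,(f(x)-f(y))(h(x)-h(y)),
\]
and $\Dir(f)=\Dir(f,f)$. For $f\ge0$, let $\Ent(f)=\E[f\log f]-\E f\,\log\E f$. The \emph{log-Sobolev constant} is
\[
\alpha=\inf\Big\{\frac{\Dir(f)}{\Ent(f^2)}:\ \Ent(f^2)\neq0\Big\}.
\]
Since $\Dir(|f|)\le\Dir(f)$, continuity shows that strictly positive functions give the same infimum.

The \emph{spectral gap} $\lambda$ is the least nonzero eigenvalue of $-L$. For $t>0$, the matrix $P_t=e^{tL}$ is stochastic, has strictly positive entries and is self-adjoint for $\langle\cdot,\cdot\rangle$. Moreover, $\|P_tf\|_2\le e^{-\lambda t}\|f\|_2$ whenever $\E f=0$.

The next result is classical [1,2]. Its constant matters here, so a proof is included in the appendix.

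\begin{proposition}{\bf (Hypercontractivity)}\label{prop:gross}
Let $1<p\le q<\infty$ and suppose that $q-1\le e^{4\alpha t}(p-1)$. Then $\|P_tf\|_q\le\|f\|_p$ for every $f$.
\end{proposition}

\subsection{Words and Their Branching Kernels}

Fix $t>0$. We write $P=P_t$ and
\[
\Phi(h)=P(h^2),
\]
and we denote by $\Phi^j$ the $j$th iterate of this quadratic map.

\begin{definition}{\bf (Words and branching kernels)}
A word of level $j\ge0$ is an element of $\Omega^{2^j}$. Each word of level $j+1$ is the concatenation $ab$ of two words of level $j$. To each word we attach a nonnegative function on $\Omega$ as follows. At level $0$, $\kappa_a$ is the indicator function of the state $a$. At higher levels,
\[
\kappa_{ab}=P(\kappa_a\kappa_b).
\]
For a word $a$ and a function $h$, we write $h[a]=\prod_i h(a_i)$.
\end{definition}

\begin{lemma}\label{lem:kernel}
Let $j\ge0$, and let $a$ range over the words of level $j$.
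\begin{itemize}
\item[{\rm (i)}] For every $h$, we have $\sum_a h[a]\,\kappa_a=\Phi^j(h)$.
\item[{\rm (ii)}] For every $x\in\Omega$, the numbers $\kappa_a(x)$ form a probability distribution $\mu_{j,x}$. It can be sampled with $2^j-1$ transitions of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is clear for $j=0$, and the inductive step is
\[
\sum_{a,b}h[ab]\,\kappa_{ab}=P\Big(\big(\textstyle\sum_a h[a]\kappa_a\big)^2\Big).
\]
Taking $h=1$ gives $\sum_a\kappa_a(x)=1$. Since $\kappa_{ab}(x)=\sum_yP(x,y)\kappa_a(y)\kappa_b(y)$, we can sample from $\mu_{j+1,x}$ by drawing $y$ from $P(x,\cdot)$ and concatenating two independent samples from $\mu_{j,y}$.
\end{proof}

Thus $\mu_{j,x}$ is the law of the leaves of a binary branching random walk started at $x$. This is the broadcast process on a tree (see [17]), and part (i) is a discrete form of McKean's branching representation [18].

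\section{A Theorem of the Alternative for Logarithmic Sobolev Inequalities}

We begin with the consequence of sign structure that we need. Part (i) below is the order-two case of [16, Proposition 3.1 and Remark 3.1]. Part (ii) is its tangent form. It is known as Picone's inequality, and it underlies the variational formula of Donsker and Varadhan [19].

\begin{proposition}{\bf (Hidden Convexity of the Dirichlet Form)}\label{prop:hidden}
\begin{itemize}
\item[{\rm (i)}] For any functions $f_1,\dots,f_k$, we have $\Dir\big((\sum_if_i^2)^{1/2}\big)\le\sum_i\Dir(f_i)$.
\item[{\rm (ii)}] For any $f$ and any strictly positive $w$, we have $\Dir(f^2/w,w)\le\Dir(f)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\bar f=(\sum_if_i^2)^{1/2}$. Then $\bar f(x)\bar f(y)\ge\sum_if_i(x)f_i(y)$, with equality when $x=y$. Multiply by $-\pi(x)L(x,y)$, which is nonpositive for $x\ne y$, and sum over $x,y$. This proves (i). In particular, $\Dir(\sqrt{w^2+sf^2})\le\Dir(w)+s\Dir(f)$ for $s\ge0$, with equality at $s=0$. Comparing the derivatives at $s=0$ proves (ii).
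\end{proof}

The next lemma converts a function of small energy and large entropy into a failure of hypercontractivity. Converses of this kind go back to Simon and H{\o}egh-Krohn [20]; see also [2].

\begin{lemma}\label{lem:converse}
Let $f>0$ with $\|f\|_2=1$, let $1<p<2$, and put $v=f^{2/p}$. Then $\|v\|_p=1$ and, for all $s\ge0$,
\[
\log\|P_sv\|_2\ \ge\ \Big(\frac1p-\frac12\Big)\Ent(f^2)-s\,\Dir(f).
\]
\end{lemma}

\begin{proof}
Let $w_s=P_sv$. By Proposition \ref{prop:hidden}(ii),
\[
\frac{d}{ds}\E[f^2\log w_s]=-\Dir(f^2/w_s,w_s)\ge-\Dir(f).
\]
Hence $\E[f^2\log w_s]\ge\frac1p\Ent(f^2)-s\Dir(f)$. Jensen's inequality for the probability measure $f^2\pi$ gives
\[
\log\|w_s\|_2=\tfrac12\log\E\big[f^2\,(w_s/f)^2\big]\ge\E[f^2\log w_s]-\tfrac12\Ent(f^2).
\]
Combining the two estimates proves the lemma.
\end{proof}

For $p=3/2$, the optimality condition for the norm is a quadratic equation. The correspondence between such matrix norms and fixed points of tree recursions was used by Galanis, \v{S}tefankovi\v{c} and Vigoda [21] in their study of spin systems.

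\begin{lemma}{\bf (A Quadratic Fixed Point)}\label{lem:fixed}
Suppose that $\alpha<1/(3t)$. Then there are a number $\Lambda>1$ and a nonconstant function $g>0$ such that
\begin{equation}\label{eq:fixed}
P(g^2)=\Lambda g\qquad\mbox{and}\qquad\|g\|_3=1.
\end{equation}
Put $D=\log\|g\|_8$. If in addition $e^{4\alpha t}\ge3$, then
\begin{equation}\label{eq:gap}
4\sqrt D\ \ge\ 1-2e^{-\lambda t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the maximum of $\langle v,Pv\rangle=\|P_{t/2}v\|_2^2$ over all $v\ge0$ with $\|v\|_{3/2}=1$. By assumption, there is $f>0$ with $\|f\|_2=1$ and $t\Dir(f)<\frac13\Ent(f^2)$. Lemma \ref{lem:converse} with $p=3/2$ and $s=t/2$ gives
\[
\log\Lambda\ge\tfrac13\Ent(f^2)-t\Dir(f)>0 .
\]
A maximizer $v$ is strictly positive. Indeed, raising a zero coordinate to $s$ increases $\langle v,Pv\rangle$ by at least a positive multiple of $s$, while it changes $\|v\|_{3/2}$ by $O(s^{3/2})$. The Lagrange condition therefore says that $Pv$ is a multiple of $v^{1/2}$. Pairing with $v$ shows that the multiple is $\Lambda$. So $g=v^{1/2}$ satisfies (\ref{eq:fixed}), and it is nonconstant because $\Lambda>1$.

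Now suppose that $e^{4\alpha t}\ge3$, so that $\|Ph\|_4\le\|h\|_2$ for all $h$ by Proposition \ref{prop:gross}. Put $\sigma=\|g^2-\E[g^2]\|_2>0$ and $\psi=g-\E g$. By (\ref{eq:fixed}), $\psi=\Lambda^{-1}P(g^2-\E[g^2])$. Hence $\|\psi\|_2\le e^{-\lambda t}\sigma$ and $\|\psi\|_4\le\sigma$. As $0<\E g\le1$,
\[
\sigma\le\|g^2-(\E g)^2\|_2=\|2(\E g)\psi+\psi^2\|_2\le2e^{-\lambda t}\sigma+\sigma^2 .
\]
Thus $\sigma\ge1-2e^{-\lambda t}$.

Finally, $D\ge0$ and $\E[g^4]\le e^{4D}$. From $1=(\E[g^3])^2\le\E[g^2]\,\E[g^4]$ we get $\E[g^2]\ge e^{-4D}$. If $D\le1/8$, it follows that $\sigma^2\le e^{4D}-e^{-8D}\le16D$, which gives (\ref{eq:gap}). If $D>1/8$, then (\ref{eq:gap}) is trivial.
\end{proof}

We will write $g$ as a sum of known functions with unknown weights, and measure such a decomposition by the sum of the norms of its terms. The following inequality shows how this quantity behaves under squaring. As in [16], its proof replaces the mixture by a coordinatewise power mean.

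\begin{proposition}{\bf (H\"older Inequality for Mixtures)}\label{prop:holder}
Let $(u_a)$ be a finite family of nonnegative functions with sum $g\neq0$. Let $q\ge1$ and $p=(q+3)/4$. Then
\[
\sum_{a,b}\|u_au_b\|_p\ \le\ \|g\|_3^{3/(2p)}\Big(\sum_a\|u_a\|_q\Big)^{q/(2p)} .
\]
\end{proposition}

\begin{proof}
Discard the terms that vanish identically. Put
\[
N=\sum_a\|u_a\|_q,\qquad \omega_a=\frac{\|u_a\|_q}{N},\qquad z_a=\frac{u_a}{\omega_a},\qquad \bar z=\Big(\sum_a\omega_az_a^q\Big)^{1/q}.
\]
Then $\sum_a\omega_a=1$, $\sum_a\omega_az_a=g$ and $\|\bar z\|_q=N$. Since $p=\frac34+\frac q4$, H\"older's inequality gives, at every point of $\Omega$,
\[
\sum_a\omega_az_a^p\le g^{3/4}\,\bar z^{\,q/4}.
\]
Using Jensen's inequality, this bound, and the Cauchy--Schwarz inequality in turn, we get
\begin{align*}
\Big(\sum_{a,b}\|u_au_b\|_p\Big)^p
&=\Big(\sum_{a,b}\omega_a\omega_b\|z_az_b\|_p\Big)^p
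\le\E\Big[\Big(\sum_a\omega_az_a^p\Big)^2\Big]\\
&\le\E\big[g^{3/2}\,\bar z^{\,q/2}\big]\le\|g\|_3^{3/2}N^{q/2}. \qedhere
\end{align*}
\end{proof}

\begin{remark}{\bf (The exponent)}
{\rm Estimating each product separately would give the square of the sum of the norms. Proposition \ref{prop:holder} gives the exponent $2q/(q+3)$, which tends to $1/2$ as $q\to1$. Each doubling of the word length can therefore halve the logarithm of this sum. This is why words of length $O(\log n)$ will suffice.}
\end{remark}

Fix $\varepsilon>0$. The following constants depend only on $\varepsilon$:
\[
C=e^{7/\varepsilon},\qquad D_0=\frac1{16}\Big(1-\frac1{\sqrt{1+\varepsilon/2}}\Big)^2,\qquad \eta=\frac{D_0}{8C}.
\]
Let $r_0$ be the least positive integer with $7(1+\varepsilon)^{-r_0}\le2$, and put
\[
R=\max\Big\{r_0,\ \Big\lfloor\log_2\frac{4C\log n}{D_0}\Big\rfloor\Big\}.
\]
For fixed $\varepsilon$, we have $2^R=O(\log n)$.

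\begin{definition}{\bf (Violating words)}\label{def:viol}
Given an integer $r\ge r_0$, define
\[
q_j=1+7(1+\varepsilon)^{j-r},\qquad p_j=\frac{q_j+3}{4},\qquad j=0,1,\dots,r.
\]
Let $0\le j<r$, and let $a,b$ be words of level $j$. The word $ab$ is called $r$-violating if
\[
\|P(\kappa_a\kappa_b)\|_{q_{j+1}}>e^{\eta}\,\|\kappa_a\kappa_b\|_{p_j}.
\]
\end{definition}

These exponents satisfy
\begin{equation}\label{eq:exponents}
q_0\le3,\qquad q_r=8,\qquad \frac{q_{j+1}-1}{p_j-1}=4+4\varepsilon .
\end{equation}

\begin{theorem}{\bf (Alternative for Logarithmic Sobolev Inequalities)}\label{th:alt}
Let $\varepsilon>0$ and $t>0$, and consider the following statements:
\begin{itemize}
\item[{\rm (i)}] $\alpha\ge1/(3t)$;
\item[{\rm (ii)}] $e^{2\lambda t}\le4+2\varepsilon$;
\item[{\rm (iii)}] there is an $r_0$-violating word;
\item[{\rm (iv)}] there are $r\in\{r_0,\dots,R\}$, $j\in\{1,\dots,r\}$ and $x\in\Omega$ such that a word drawn from $\mu_{j,x}$ is $r$-violating with probability at least $\eta^2n^{-2-8C}$.
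\end{itemize}
Each of {\rm (ii)}, {\rm (iii)} and {\rm (iv)} implies that
\begin{equation}\label{eq:upper}
\alpha<\frac{\log(4+4\varepsilon)}{4t}.
\end{equation}
If $e^{4\alpha t}\ge3$, then at least one of the four statements holds.
\end{theorem}

\begin{proof}
Statement (ii) implies (\ref{eq:upper}) because $\alpha\le\lambda/2$. If (\ref{eq:upper}) fails, then Proposition \ref{prop:gross} and (\ref{eq:exponents}) show that no word is violating. This proves the first assertion.

For the second, suppose that $e^{4\alpha t}\ge3$ and that (i) and (ii) fail. Take $g$, $\Lambda$ and $D$ from Lemma \ref{lem:fixed}. As (ii) fails, $2e^{-\lambda t}<(1+\varepsilon/2)^{-1/2}$. So (\ref{eq:gap}) gives $D\ge D_0$. Let $r$ be the least integer such that $r\ge r_0$ and
\begin{equation}\label{eq:r}
2^rD>2C\log n .
\end{equation}
Below, the exponents $p_j,q_j$ and the term ``violating'' refer to this $r$.

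\medskip
\noindent[Step 1: Decompositions of $g$.] For a word $a$ of level $j$, define
\[
u_a=\Lambda^{1-2^j}g[a]\,\kappa_a .
\]
By (\ref{eq:fixed}), $\Phi^j(g)=\Lambda^{2^j-1}g$. Lemma \ref{lem:kernel}(i) and the definition of the kernels then give
\begin{equation}\label{eq:decomp}
\sum_{a\in\Omega^{2^j}}u_a=g\qquad\mbox{and}\qquad u_{ab}=\Lambda^{-1}P(u_au_b).
\end{equation}
For $0\le j\le r$, put
\[
N_j=\sum_{a\in\Omega^{2^j}}\|u_a\|_{q_j}.
\]
For $j\ge1$, let $V_j$ be the part of this sum contributed by the violating words. At level $0$ there are $n$ terms, each at most $\|g\|_{q_0}\le\|g\|_3=1$. At level $r$ we use (\ref{eq:decomp}) and the triangle inequality. This gives
\begin{equation}\label{eq:ends}
N_0\le n\qquad\mbox{and}\qquad N_r\ge\|g\|_8=e^D .
\end{equation}

\medskip
\noindent[Step 2: $V_j>\eta$ for some $j\in\{1,\dots,r\}$.] Suppose not. The inequality in Definition \ref{def:viol} is unchanged when $\kappa_a\kappa_b$ is multiplied by a positive number. Since $\Lambda>1$, a word $ab$ of level $j+1$ that is not violating satisfies $\|u_{ab}\|_{q_{j+1}}\le e^\eta\|u_au_b\|_{p_j}$. By Proposition \ref{prop:holder}, (\ref{eq:decomp}) and $\|g\|_3=1$,
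\[
N_{j+1}\le e^\eta N_j^{\theta_j}+\eta,\qquad\mbox{where }\ \theta_j=\frac{q_j}{2p_j}\le\frac{q_j}2 .
\]
Put $\ell_j=\log\max\{1,N_j\}$. As $e^\eta+\eta\le e^{2\eta}$, we obtain
\[
\ell_{j+1}\le\theta_j\ell_j+2\eta .
\]
For $0\le i\le r$, the bound $q_j\le e^{q_j-1}$ gives
\[
\prod_{j=i}^{r-1}\theta_j\le2^{i-r}\exp\Big(7\sum_{k\ge1}(1+\varepsilon)^{-k}\Big)=C\,2^{i-r}.
\]
Iterating the recursion and using (\ref{eq:ends}) and (\ref{eq:r}), we find
\[
D\le\ell_r\le C2^{-r}\log n+2\eta\sum_{i=1}^rC2^{i-r}<\frac D2+4C\eta=\frac D2+\frac{D_0}2\le D .
\]
This is a contradiction.

If $r=r_0$, then Step 2 proves (iii). So assume that $r>r_0$. By the minimality of $r$,
\begin{equation}\label{eq:budget}
2^rD\le4C\log n .
\end{equation}
Since $D\ge D_0$, this implies $r\le R$.

\medskip
\noindent[Step 3: Violating words are not too rare.] Fix $j$ with $V_j>\eta$. Let $\mathcal V$ be the set of violating words of level $j$, and put $\beta=\max_x\mu_{j,x}(\mathcal V)$. For $u\ge0$, we have $\|u\|_{q_j}\le\|u\|_8\le\sum_x\pi(x)^{1/8}u(x)$. Also $u_a\le g[a]\kappa_a$. The Cauchy--Schwarz inequality and Lemma \ref{lem:kernel}(i), applied to $g^2$, give
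\begin{equation}\label{eq:V}
V_j\le\sum_x\pi(x)^{1/8}\sum_{a\in\mathcal V}g[a]\,\kappa_a(x)
\le\sqrt\beta\,\sum_x\Big(\pi(x)^{1/4}\,\Phi^j(g^2)(x)\Big)^{1/2}.
\end{equation}
Since $e^{4\alpha t}\ge3$, Proposition \ref{prop:gross} shows that $\|\Phi(h)\|_4\le\|h^2\|_2=\|h\|_4^2$ for every $h$. Hence, for every $x$,
\[
\pi(x)^{1/4}\,\Phi^j(g^2)(x)\le\|\Phi^j(g^2)\|_4\le\|g^2\|_4^{2^j}=\exp(2^{j+1}D)\le n^{8C},
\]
where the last step uses (\ref{eq:budget}). Substituting in (\ref{eq:V}) gives $\eta<\sqrt\beta\,n^{1+4C}$. So (iv) holds.
\end{proof}

\begin{remark}{\bf (Why sampling is needed)}
{\rm There are $n^{\Theta(\log n)}$ words of level $R$, so listing them would take quasi-polynomial time. Step 3 shows that each leaf costs only a factor $e^{O(D)}$ in probability, while Step 2 needs only $O((\log n)/D)$ leaves. The unknown number $D$ cancels, and the total cost is polynomial.}
\end{remark}

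\section{Application: Approximating the Log-Sobolev Constant}

In this section, $L$ is given as a matrix of rational numbers, and running times are measured in its bit length. Fix a rational $\varepsilon>0$ and put $\gamma=\min\{\varepsilon,1/5\}$. Theorem \ref{th:alt} leads to the following procedure. It never computes the fixed point $g$.

\medskip
\noindent{\bf Test at time $t$.}
\begin{enumerate}[1.]
\item Accept if $e^{2\lambda t}\le4+2\varepsilon$.
\item List all words of levels $1,\dots,r_0$. Accept if one of them is $r_0$-violating.
\item For each $r\in\{r_0,\dots,R\}$, $j\in\{1,\dots,r\}$ and $x\in\Omega$, draw $M=\lceil10\,\eta^{-2}n^{2+8C}\rceil$ independent words from $\mu_{j,x}$. Accept if one of them is $r$-violating.
\item Otherwise reject.
\end{enumerate}

\noindent{\bf Algorithm.} Run the test at the points $t=(1+\gamma)^k$ of a geometric grid covering the interval
\[
\Big[\frac1{2\lambda},\ \frac{2+\log(1/\pi_*)}{\lambda}\Big].
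\]
Output $\widehat\alpha=\log(4+4\varepsilon)/(4t)$ for the largest accepted $t$. If no test accepts, output $\widehat\alpha=\lambda/2$.

\begin{theorem}{\bf (Constant-Factor Approximation)}\label{th:alg}
For each fixed rational $\varepsilon>0$, the algorithm can be implemented in randomized polynomial time. For every irreducible reversible generator $L$, its output always satisfies $\alpha\le\widehat\alpha$. With probability at least $0.99$, it also satisfies
\[
\widehat\alpha\le\tfrac34(1+\gamma)\log(4+4\varepsilon)\cdot\alpha .
\]
The factor tends to $\frac32\log2$ as $\varepsilon\to0$, and it is less than $1.04$ for $\varepsilon=10^{-4}$.
\end{theorem}

\begin{proof}
We first assume exact arithmetic. An accepting test has found statement (ii) or a violating word, so (\ref{eq:upper}) holds for its value of $t$. Together with $\alpha\le\lambda/2$, this gives $\alpha\le\widehat\alpha$ in all cases.

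By the first pair of bounds in (\ref{eq:classical}), the grid contains a point $t$ with
\[
\frac1{3(1+\gamma)\alpha}\le t<\frac1{3\alpha}.
\]
At this point, statement (i) of Theorem \ref{th:alt} fails, and $4\alpha t\ge10/9>\log3$. So one of (ii), (iii) and (iv) holds. In the first two cases the test accepts. In the third, it rejects with probability at most $(1-\eta^2n^{-2-8C})^M\le e^{-10}$. When it accepts, $\widehat\alpha\le\log(4+4\varepsilon)/(4t)$, which gives the stated ratio.

Each test examines polynomially many words. Each word has length $O(\log n)$, so its kernel is computed with $O(\log n)$ matrix--vector products. The numbers $\log(1/\pi_*)$ and $|\log\lambda|$ are polynomially bounded in the input length. Hence the grid has polynomially many points, each of polynomial bit length.

It remains to treat rounding. The gap $\lambda$ can be computed to any polynomial number of bits. We implement step 1 so that it accepts whenever $e^{2\lambda t}\le4+2\varepsilon$, and accepts only if $e^{2\lambda t}<4+4\varepsilon$.

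Next, write $L=\rho(K-I)$, where $\rho=\max_x|L(x,x)|$ and $K$ is stochastic. Let $k\ge0$ be the least integer with $s:=2^{-k}\rho t\le1$. Then
\[
P_t=\Big(e^{-s}\sum_{i\ge0}\frac{s^iK^i}{i!}\Big)^{2^k}.
\]
All terms are nonnegative. By irreducibility, each entry of the series is at least $2^{-B}$, with $B$ polynomial in the input length. Truncating the series and squaring $k$ times, with polynomially many bits, therefore computes every entry of $P_t$ with exponentially small relative error.

Kernels and norms are formed from these entries by sums, products and powers of nonnegative numbers, so no cancellation occurs. We skip words with $\kappa_a\kappa_b=0$. For the others, we compute the ratio of the two norms in Definition \ref{def:viol} within a factor $e^{\eta/4}$, and accept when the computed ratio exceeds $e^{\eta/2}$. This accepts every violating word. It accepts a word only if the true ratio exceeds one, which still implies (\ref{eq:upper}) by Proposition \ref{prop:gross}. Finally, sampling with rounded transition probabilities changes the probability of each word by a factor of at most two. So the failure probability is at most $e^{-5}<0.01$. The output can be evaluated to any desired precision.
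\end{proof}

\begin{remark}{\bf (Certificates and running time)}
{\rm Each upper bound comes with a certificate that can be checked deterministically, namely the spectral gap or a single word. Repeating the algorithm and taking the least output makes the failure probability exponentially small. For $\varepsilon\le1$, the exponent of $n$ in the running time is $e^{O(1/\varepsilon)}$. For $\varepsilon=7$, the ratio is below $3.2$ and $M=O(n^{24})$. We make no claim of practical efficiency.}
\end{remark}

Two related quantities can now be approximated as well. For $q>2$, the \emph{hypercontractivity time} is
\[
T_q=\inf\{s>0:\ \|P_sf\|_q\le\|f\|_2\ \mbox{ for all } f\}.
\]
For a nonempty set $S\subset\Omega$, let $\lambda(S)$ be the minimum of $\Dir(f)/\|f\|_2^2$ over nonzero $f$ supported in $S$, and put
\[
\chi=\min_{0<\pi(S)\le1/2}\ \frac{\lambda(S)}{\log(1/\pi(S))}.
\]

\begin{corollary}{\bf (Hypercontractivity Times and Small Sets)}
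For each fixed $q>2$, the time $T_q$ can be approximated in randomized polynomial time within the factor $1.04\,q\log(q-1)/(2q-4)$. This is less than $1.15$ for $q=4$. The parameter $\chi$ can be approximated in randomized polynomial time within a universal constant factor.
\end{corollary}

\begin{proof}
Let $1/p=1-1/q$. By self-adjointness, the $2\to q$ and $p\to2$ norms of $P_s$ are equal. Lemma \ref{lem:converse} and Proposition \ref{prop:gross} then give
\begin{equation}\label{eq:Tq}
\frac12-\frac1q\le\alpha T_q\le\frac{\log(q-1)}4 .
\end{equation}
It is known that $\alpha\le\chi\le c\,\alpha$ for a universal constant $c$ (see [7], and also [6]). Both claims now follow from Theorem \ref{th:alg}.
\end{proof}

\subsection{Examples}

The first example shows that the two classical estimates can fail on the same chain. The second explains the constant $\frac32\log2$. Let $\Pi_N$ be the $N\times N$ matrix with all entries $1/N$. We use the following facts from [2]. The generator $\Pi_N-I$ has spectral gap $1$. Its log-Sobolev constant is $\alpha_N=(1-2/N)/\log(N-1)$ for $N\ge3$, and $\alpha_2=1/2$. For a product of independent chains, both $\alpha$ and $\lambda$ equal the minimum over the factors.

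\begin{example}{\bf (Both classical estimates are inaccurate)}
{\rm Let $m$ be large, and put $N=2^m$ and $A=\sqrt{\log m}$. Take the product of one chain with generator $\alpha_N^{-1}(\Pi_N-I)$ and $m$ chains with generator $2A(\Pi_2-I)$. It has $n=4^m$ states, $\alpha=1$ and $\lambda/2=A$.

From any starting state, the squared $L^2$ distance to stationarity at time $s$ is at least $(1+e^{-4As})^m-1\ge me^{-4As}$. Hence $\tau\ge(\log m)/(4A)=A/4$. So $\lambda/2$ overestimates $\alpha$, and $1/(2\tau)$ underestimates it, each by a factor of order at least $\sqrt{\log\log n}$.}
\end{example}

\begin{example}\label{ex:sharp}{\bf (The origin of the factor $\frac32\log2$)}
{\rm The maximum $\Lambda$ in the proof of Lemma \ref{lem:fixed} exceeds one exactly when $t<2T_3$. By (\ref{eq:Tq}),
\[
\tfrac13\le2\alpha T_3\le\tfrac12\log2 .
\]
Neither bound can be improved. Let $L=\Pi_N-I$ and $v=1+\psi$ with $\E\psi=0$. Then $\langle v,P_tv\rangle=1+e^{-t}\|\psi\|_2^2$.

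For $N=2$ and small $\psi$, we have $\|v\|_{3/2}^2=1+\frac12\|\psi\|_2^2+o(\|\psi\|_2^2)$. So $2T_3\ge\log2$, and the upper bound is attained.

For general $N$, we have $\|\psi\|_2^2\le N^{1/3}\|\psi\|_{3/2}^2$. The martingale convexity inequality of Ricard and Xu [22] gives $\|v\|_{3/2}^2\ge1+\frac12\|\psi\|_{3/2}^2$. Hence $2T_3\le\frac13\log N+\log2$, and $2\alpha T_3\to\frac13$ as $N\to\infty$.

Thus even the exact value of $T_3$ determines $\alpha$ only within the factor $\frac32\log2$.}
\end{example}

\section{Perspectives}

In [16], sign structure makes a convex relaxation exact in one step. For the log-Sobolev constant, the entropy term prevents this. What remains is a contraction: unless a certificate appears, each squaring roughly halves the logarithmic cost of a decomposition of the optimizer. The following questions are not settled here.

\begin{itemize}
\item[(a)] Is there a polynomial-time approximation scheme for $\alpha$? Example \ref{ex:sharp} limits the present analysis, but it is not a hardness result. Exponents closer to $2$ would reduce the loss. Their optimality conditions contain fractional powers, for which we have no analogue of Lemma \ref{lem:kernel}(i).
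\item[(b)] Can the sampling step be made deterministic in polynomial time?
\item[(c)] Can the modified log-Sobolev constant, defined with $\Dir(f,\log f)$ in place of $\Dir(\sqrt f)$, also be approximated within a constant factor?
\end{itemize}

\section{Conclusion}

We proved a theorem of the alternative for logarithmic Sobolev inequalities, in which the certificates are the spectral gap and short words over the state space. It follows that the log-Sobolev constant of every finite reversible Markov chain can be approximated within $4\%$ in randomized polynomial time.

\section*{References}

\begin{enumerate}[1.]
\item Gross, L.: Logarithmic Sobolev inequalities, Amer. J. Math., 97, 1061--1083, (1975).

\item Diaconis, P., Saloff-Coste, L.: Logarithmic Sobolev inequalities for finite Markov chains, Ann. Appl. Probab., 6, 695--750, (1996).

\item Saloff-Coste, L.: Lectures on finite Markov chains. In: Lectures on Probability Theory and Statistics, Lecture Notes in Math. 1665, Springer, 301--413, (1997).

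\item Chen, G.-Y., Sheu, Y.-C.: On the log-Sobolev constant for the simple random walk on the $n$-cycle: the even cases, J. Funct. Anal., 202, 473--485, (2003).

\item Faust, O., Fawzi, H.: Sum-of-squares proofs of logarithmic Sobolev inequalities on finite Markov chains, IEEE Trans. Inform. Theory, 70, (2024).

\item Goel, S., Montenegro, R., Tetali, P.: Mixing time bounds via the spectral profile, Electron. J. Probab., 11, 1--26, (2006).

\item Hermon, J., Peres, Y.: A characterization of $L_2$ mixing and hypercontractivity via hitting times and maximal inequalities, Probab. Theory Related Fields, 170, 769--800, (2018).

\item Raghavendra, P., Steurer, D., Tetali, P.: Approximations for the isoperimetric and spectral profile of graphs and related parameters, Proc. STOC, (2010).

\item Raghavendra, P., Steurer, D.: Graph expansion and the unique games conjecture, Proc. STOC, (2010).

\item Bhaskara, A., Vijayaraghavan, A.: Approximating matrix $p$-norms, Proc. SODA, 497--511, (2011).

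\item Pirazzini, M., Spielman, D.A.: A fast and accurate algorithm for the $p\to q$ norm of sparse non-negative matrices, arXiv:2611.09601, (2026).

\item Barak, B., Brand\~ao, F.G.S.L., Harrow, A.W., Kelner, J., Steurer, D., Zhou, Y.: Hypercontractivity, sum-of-squares proofs, and their applications, Proc. STOC, (2012).

\item Hopkins, S.B., Tiegel, S.: Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications, arXiv:2605.25303, (2026).

\item Bhattiprolu, V., Ghosh, M., Guruswami, V., Lee, E., Tulsiani, M.: Weak decoupling, polynomial folds, and approximate optimization over the sphere, Proc. FOCS, (2017).

\item Barak, B., Kelner, J., Steurer, D.: Rounding sum-of-squares relaxations, Proc. STOC, (2014).

\item Hu, S., Li, G., Qi, L.: A tensor analogy of Yuan's theorem of the alternative and polynomial optimization with sign structure, J. Optim. Theory Appl., 168, 446--474, (2016).

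\item Evans, W., Kenyon, C., Peres, Y., Schulman, L.J.: Broadcasting on trees and the Ising model, Ann. Appl. Probab., 10, 410--433, (2000).

\item McKean, H.P.: Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov, Comm. Pure Appl. Math., 28, 323--331, (1975).

\item Donsker, M.D., Varadhan, S.R.S.: Asymptotic evaluation of certain Markov process expectations for large time, I, Comm. Pure Appl. Math., 28, 1--47, (1975).

\item Simon, B., H{\o}egh-Krohn, R.: Hypercontractive semigroups and two dimensional self-coupled Bose fields, J. Funct. Anal., 9, 121--180, (1972).

\item Galanis, A., \v{S}tefankovi\v{c}, D., Vigoda, E.: Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region, J. ACM, 62, no. 6, (2015).

\item Ricard, \'E., Xu, Q.: A noncommutative martingale convexity inequality, Ann. Probab., 44, 867--882, (2016).
\end{enumerate}

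\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:gross}]
This is Gross's argument, combined with the Stroock--Varopoulos inequality. Since $|P_tf|\le P_t|f|$, continuity allows us to assume that $f>0$. For $0<b<a$ and $k>1$, the Cauchy--Schwarz inequality gives
\[
(a^{k/2}-b^{k/2})^2=\frac{k^2}4\Big(\int_b^az^{k/2-1}dz\Big)^2\le\frac{k^2}{4(k-1)}(a-b)(a^{k-1}-b^{k-1}).
\]
Hence, for every $w>0$,
\[
\Dir(w,w^{k-1})\ge\frac{4(k-1)}{k^2}\,\Dir(w^{k/2})\ge\frac{4\alpha(k-1)}{k^2}\Ent(w^k).
\]
Now take $w=P_sf$ and $k=k(s)=1+(p-1)e^{4\alpha s}$. Then $k'=4\alpha(k-1)$, and so
\[
\frac d{ds}\log\|P_sf\|_{k(s)}=\frac1{\E[w^k]}\Big(\frac{k'}{k^2}\Ent(w^k)-\Dir(w,w^{k-1})\Big)\le0 .
\]
As $q\le k(t)$, we conclude that $\|P_tf\|_q\le\|P_tf\|_{k(t)}\le\|f\|_p$.
\end{proof}

\end{document}
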